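\documentclass[11pt]{article}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Polynomial bounds for affinely dependent Euclidean Ramsey sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a spherical set of at most $d+3$ points that affinely spans $\R^d$. We prove that every $r$-colouring of $\R^n$ has a monochromatic isometric copy of $X$ once $n\geq r^{C}$, where $C$ depends only on $X$. This covers the regular pentagon and all cyclic quadrilaterals and pentagons, and it holds more generally for all spherical sets of complexity one. We first treat measurable subsets of a sphere, using a heat flow and an inverse theorem. We then show that an arbitrary colouring avoiding $X$ can be made measurable without adding colours.
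\end{abstract}

\section{Introduction}

A finite Euclidean set $X$ is Ramsey if for each $r$ there is a dimension $n$ such that no $r$-colouring of $\R^n$ avoids a monochromatic isometric copy of $X$. Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus \cite{EGMRSS} showed that Ramsey sets are spherical. Mirabi \cite{Mirabi} and Moore \cite{Moore} proved that the property survives the addition of a point outside the affine hull, as conjectured in \cite{ILW}. Soon afterwards P\'alv\"olgyi \cite{Pal} presented a spherical set that is not Ramsey, and OpenAI \cite{OpenAI} characterized the Ramsey sets algebraically.

Much less is known about how large $n$ must be. For simplices and their products, $n=O(\log r)$ suffices by a theorem of Frankl and R\"odl \cite{FR}. Whether this holds for every Ramsey set is open; see \cite{KSZ}. The difficulty lies in affine dependencies. K\v{r}\'{\i}\v{z}'s proof for the regular pentagon \cite{Kriz} iterates Ramsey's theorem. The proof in \cite{OpenAI}, which was the first to cover all cyclic quadrilaterals, uses ultrafilters and the Hales--Jewett theorem. To our knowledge no polynomial bound was known in either case.

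We prove such a bound. Following Green and Tao \cite{GT2}, say that $X$ has \emph{complexity one} if, for every $x\in X$, the set $X\setminus\{x\}$ can be covered by two affine subspaces that miss $x$.

\begin{theorem}\label{thm:main}
Let $X$ be a finite spherical set of complexity one. There is a constant $C$ such that, if $r\geq2$ and $n\geq r^C$, then every $r$-colouring of $\R^n$ contains a monochromatic isometric copy of $X$. In particular, this holds for every spherical set with $|X|\leq\dim\operatorname{aff}(X)+3$, and so for every spherical set of at most five points.
\end{theorem}

The colourings are arbitrary and $X$ need have no symmetry. For example, the theorem applies to the kites of Leader, Russell and Walters \cite{LRW}, which lie in no finite transitive set. It also applies to any $2d+1$ points in general position on a sphere in $\R^d$. The hypothesis is preserved by the one-point extensions of \cite{Mirabi,Moore}.

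The proof has three steps. Section~\ref{sec:heat} counts copies of $X$ on a sphere after a slight smoothing, provided that the gradient of the smoothed function has no preferred direction. Section~\ref{sec:phases} shows that the smoothing changes the count only in the presence of a linear phase. Passing to a subsphere removes both obstacles, which settles the measurable case. Section~\ref{sec:means} reduces arbitrary colourings to measurable ones.

\textbf{Note.} Several ideas come from earlier work. Proposition~\ref{prop:heat} is a substitute for Borell's reverse hypercontractivity \cite{Borell}, which Guruswami and Li \cite{GL} used to find simplices on spheres. Its proof uses heat flow as in \cite{CLL}, together with hyperplane hashing \cite{Charikar} and the connection between hashing and noise stability \cite{OWZ}. Proposition~\ref{prop:inverse} has the shape of the inverse theorem of Bhangale, Khot and Minzer for product spaces \cite{BKM}. Theorem~\ref{thm:transfer} is an analogue of recent transfer theorems for forbidden distances \cite{Davies,KKV}, and one step in it is a version of the symmetry argument of \cite{GT1}. Related density problems are studied over finite fields in \cite{LMP,Sun}, and for large dilates in \cite{Dilates}.

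\section{A heat flow argument}\label{sec:heat}

We begin by checking the last sentence of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:gale}
A spherical set $X$ with $|X|\leq\dim\operatorname{aff}(X)+3$ has complexity one.
\end{lemma}

\begin{proof}
The space of affine dependencies of $X$ has dimension at most two. No three points are collinear, so every nonzero dependency involves at least four points. Fix $x\in X$. We can choose $J\subseteq X\setminus\{x\}$, with $|J|\leq 2$, such that no nonzero dependency vanishes on $J$. Then $x$ is not in the affine hull of $X\setminus(J\cup\{x\})$. Nor is it in $\operatorname{aff}(J)$.
\end{proof}

From now on $X=\{a_1,\ldots,a_k\}$ has complexity one, $k\geq2$, and the $a_j$ are unit vectors that affinely span $\R^d$. For each $i$, fix affine functions $\ell_i,\ell_i'$ with
$$
\ell_i(a_i)=\ell'_i(a_i)=1,\qquad \ell_i(a_j)\ell'_i(a_j)=0\quad(j\neq i).
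$$
We may take them linearly independent, since if $\ell_i'=\ell_i$ then any other affine function equal to $1$ at $a_i$ will serve as $\ell_i'$. In this section and the next, $C$ and $c$ are positive constants depending only on $X$, which may change from line to line, and $n$ is large in terms of $X$.

Let $S\subseteq\R^n$ be the unit sphere, with probability measure $\sigma$. For $1/16\leq s\leq1/8$, put $p_j=(\sqrt{1-s},\sqrt s\,a_j)\in\R^{d+1}$. We regard an affine function $\ell$ also as the linear functional with $\ell(p_j)=\ell(a_j)$. Let $U:\R^{d+1}\to\R^n$ be a uniformly random linear isometry. The points $x_j=Up_j$ form a copy of $\sqrt s\,X$ in $S$. Define
$$
\Lambda(f_1,\ldots,f_k)=\E\prod_{j}f_j(x_j),\qquad \Lambda(f)=\Lambda(f,\ldots,f).
$$
All estimates will be uniform in $s$.

Let $P_t=e^{t\Delta}$ be the heat semigroup on $S$. It multiplies harmonics of degree $j$ by $e^{-tj(j+n-2)}$. We use the gradient bound $|\nabla P_tf|^2\leq\|f\|_\infty^2/t$ \cite[Section 4.7]{BGL}, and the hypercontractive inequality $\|P_tf\|_2\leq\|f\|_p$ for $p=1+e^{-2(n-1)t}$ \cite{MW}.

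Call a random pair $(x,x')\in S^2$ \emph{separated} if its law is $O(n)$-invariant and $|\ip{x}{x'}|\leq1-c$ outside an event of probability $e^{-cn}$.

\begin{lemma}\label{lem:pairs}
Let $(x,x')$ be separated.
\begin{itemize}
\item[(a)] For real $f$, we have $\E f(x)f(x')\leq\|P_{c/n}f\|_2^2+e^{-cn}\|f\|_2^2$.
\item[(b)] Give each point at most $N$ labels from a countable set, and let $m_\iota$ be the measure of the set of points having label $\iota$. Then $x$ and $x'$ share a label with probability at most $\sum_\iota m_\iota^{1+c}+Ne^{-cn}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $t=\ip{x}{x'}$. By the Funk--Hecke theorem and Laplace's formula for Gegenbauer polynomials, the form in (a) has eigenvalue $\E(t+\mathrm{i}\sqrt{1-t^2}\,\zeta)^j$ in degree $j$. Here $\zeta$ is a coordinate of an independent uniform point of $S^{n-2}$. Since $|\zeta|\leq1/2$ outside an exponentially unlikely event, the eigenvalue is at most $e^{-cj}+e^{-cn}$. Considering $j\leq n$ and $j>n$ separately gives (a). For (b), apply (a) and hypercontractivity to the indicator of each label.
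\end{proof}

\begin{proposition}\label{prop:heat}
There is $C$ with the following property. Let $f:S\to[0,1]$ have mean $\alpha>0$, let $1/n\leq\delta\leq1/2$, and let $0<\varepsilon\leq1/2$. Suppose that
\begin{equation}\label{eq:influence}
t\int\ip{\nabla P_tf}{u}^2\,d\sigma\leq\delta^C
\end{equation}
for all unit vectors $u$ and all $t\in[\varepsilon,1]$. Then $\Lambda(P_\varepsilon f)\geq\alpha^C-C\delta\log(1/\varepsilon)$.
\end{proposition}

\begin{proof}
Let $q\geq2$ be a constant to be chosen. Write $g=P_tf$, $v=\nabla\log g$, $v_j=v(x_j)$ and $\Phi=\prod_jg(x_j)^q$. Let $R_{ab}$ be the derivative along rotation in the $(a,b)$ coordinate plane, applied to all the $x_j$ at once. On functions of one point, $\sum_{a<b}R_{ab}^2=\Delta$. Expanding the identity $\E\sum_{a<b} R_{ab}^2\Phi=0$ gives
\begin{equation}\label{eq:flow}
\frac{d}{dt}\E\Phi=\E\,\Phi\Big(q\sum_j|v_j|^2-\sum_{a<b}(R_{ab}\log\Phi)^2\Big).
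\end{equation}
The last sum is the same in every orthonormal basis. Use a basis beginning with the columns of $U$, and keep only the terms with $a\leq d+1<b$. This bounds the sum below by $q^2|\sum_jv_j^\perp\otimes p_j|^2$, where $v_j^\perp$ is the component of $v_j$ orthogonal to the range of $U$.

The vector $v_j$ is determined by $x_j$ and orthogonal to it. Given $x_j$, the mean of $|v_j-v_j^\perp|^2$ is therefore $d|v_j|^2/(n-1)$. So, outside an event of probability $Cq/n$, we have $|v_j-v_j^\perp|\leq q^{-1/2}|v_j|$ for all $j$. Suppose that this holds and that the integrand in \eqref{eq:flow} is positive. Let $i$ maximize $|v_i|$. Applying $\ell_i$ to the tensor above gives
\begin{equation}\label{eq:aligned}
|v_i-z|\leq C_1q^{-1/2}|v_i|,\qquad\text{where }z=-\sum_{j\neq i}\ell_i(a_j)v_j,
\end{equation}
with $C_1$ independent of $q$. Also, the integrand is always at most $qk|\nabla g(x_i)|^2\leq qk/t$.

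Let $B=\{x:t|\nabla g(x)|^2\geq\delta\}$, and let $E_i$ be the event that $x_i\in B$ and \eqref{eq:aligned} holds. We claim that $\PP(E_i)\leq\delta$ for every $i$. This gives $\frac d{dt}\E\Phi\leq C\delta/t$ on $[\varepsilon,1]$. At $t=1$ we have $\E\Phi\geq\alpha^{kq}-Ce^{-n}$, and at $t=\varepsilon$ we have $\E\Phi\leq\Lambda(P_\varepsilon f)$. So the claim implies the proposition.

Suppose that $\PP(E_i)>\delta$. The vector $z$ depends only on the restriction of $U$ to $\ker\ell_i'$. Let $x,x'$ be conditionally independent copies of $x_i$ given this restriction. They form a separated pair because $p_i\notin\ker\ell'_i$. Let $c_1\leq1$ be the constant of Lemma~\ref{lem:pairs}(b) for this pair; it does not depend on $q$. With probability at least $\delta^2$, both points lie in $B$ and the angle between $v(x)$ and $v(x')$ is at most $\pi\theta$, where $\theta=O(q^{-1/2})$. Choose $q$ so that $1-\theta\geq(3/4)^{c_1}$.

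Take $N$ independent Gaussian vectors, and label each $x\in B$ by the signs of their inner products with $v(x)$. Two vectors at angle $\pi\theta'$ receive the same label with probability $(1-\theta')^N$. Let $p$ be the probability that two \emph{independent} uniform points lie in $B$ and have gradients at angle at most $\pi/3$. Then $\E\sum m_\iota^2\leq(2/3)^N+p$. Lemma~\ref{lem:pairs}(b) and Jensen's inequality give
$$
\delta^2(3/4)^{c_1N}\leq\big((2/3)^N+p\big)^{c_1}+e^{-c_1n}.
$$
Taking $N=\lceil C\log(1/\delta)\rceil$, we get $p\geq\delta^{C_2}$ for a constant $C_2$. Fix a suitable one of the two points and let $u$ be the direction of its gradient. The left side of \eqref{eq:influence} is then at least $\delta^{C_2+1}/4$, a contradiction if $C$ is large.
\end{proof}

\begin{remark}
We cannot let $\varepsilon$ tend to zero here, since a set may have structure at arbitrarily many scales. The error is only logarithmic, however, so it will be enough to compare $f$ with $P_\varepsilon f$ when $\varepsilon$ is a negative power of $n$.
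\end{remark}

\section{Linear phases and measurable sets}\label{sec:phases}

Write $e_\xi(x)=\exp(2\pi\mathrm{i}\ip{\xi}{x})$.

\begin{proposition}\label{prop:inverse}
There is $C$ with the following property. Let $n^{-1/C}\leq\eta\leq1/2$, and let $f_1,\ldots,f_k:S\to[-1,1]$ satisfy $|\Lambda(f_1,\ldots,f_k)|\geq\eta$. If $h$ is any one of the $f_j$, then $\|P_{n^{-C}}(he_{-\xi})\|_2\geq\eta^C$ for some $\xi\in\R^n$.
\end{proposition}

Call two laws \emph{close} if their total variation distance is $O(1/n)$. Such errors are negligible beside the fixed powers of $\eta$ that occur below. We need two tools.

The first is a form of Bessel's inequality. Suppose that a probability measure $\nu$ has $|\widehat\nu(\xi)|\leq1/n$ for $|\xi|\geq R$, that $|G|\leq1$, and that $\theta^2\geq2/n$. Then
\begin{equation}\label{eq:bessel}
\{\xi:|\widehat{G\nu}(\xi)|>\theta\}\text{ lies within distance $R$ of at most $2/\theta^2$ of its points.}
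\end{equation}
Indeed, if it contains $N$ points at mutual distance at least $R$, then Cauchy--Schwarz gives $N^2\theta^2\leq N+N^2/n$.

The second is the family of probability measures $\sigma_{y,K}$ with density proportional to $e^{K\ip{x}{y}}$, where $y\in S$ and $K\geq n^8$. They form a symmetric Markov kernel. If $x\sim\sigma_{y,K}$, comparison with the cap of radius $K^{-1/2}$ shows that $|x-y|\leq K^{-1/4}$ outside an event of probability $e^{-n}$. For a unit vector $w$, the density of $t=\ip xw$ has logarithmic derivative at most $2K/(1-t^2)$ in modulus. Hence
\begin{equation}\label{eq:smallball}
\PP(|\ip xw|\leq a)\leq CKa\qquad(a>0).
\end{equation}
Applying this to a vector orthogonal to $w$ gives $\PP(1-t^2\leq K^{-4})\leq C/K$. So a shift by at most $K^{-6}$ changes the law of $t$ by $O(1/K)$. Shifting by half a period, we obtain $|\widehat{\sigma_{y,K}}(\xi)|\leq1/n$ for $|\xi|\geq K^6$.

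Fix $K=n^8$, and let $K'$ be a sufficiently large fixed power of $n$. Put
$$
\widehat h_x(\xi)=\int he_{-\xi}\,d\sigma_{x,K'},\qquad M(x,x')=\sup_\xi|\widehat h_x(\xi)\,\widehat h_{x'}(\xi)|.
$$

\begin{lemma}\label{lem:local}
Let $x\sim\sigma_{y,K}$ and $x'\sim\sigma_{y',K}$ be independent, and let $n^{-c}\leq\delta\leq1/2$. If $|\E\, h(x)h(x')W(x-x')|\geq\delta$ for some function $W$ with $|W|\leq1$, then $\E M(x,x')\geq\delta^C$.
\end{lemma}

\begin{proof}
Put $b=x-x'$ and replace $W$ by $W(b)=\E[h(x)h(x')\mid b]$. The correlation is still at least $\delta^2$. Take independent copies $x_1,x_2$ of $x$ and $x_1',x_2'$ of $x'$, and set $b_1=x_1-x_1'$, $b_2=x_1-x_2'$ and $b_3=x_2-x_1'$. Two applications of Cauchy--Schwarz give
\begin{equation}\label{eq:cycle}
\E\, W(b_1)W(b_2)W(b_3)W(b_2+b_3-b_1)\geq\delta^8.
\end{equation}

We claim that the law of $\mathbf b=(b_1,b_2,b_3)$ is close to its translate by any vector of length at most $n^{-C}$. The triple $\mathbf b$ determines the tetrahedron $x_1x_2x_1'x_2'$ up to translation. Let $D$ be the Gram determinant of $\mathbf b$, and let $\sqrt{1-a^2}$, with $a\geq0$, be the circumradius. For four independent uniform points of $S$, the coarea formula shows that $\mathbf b$ has density proportional to $D^{-1/2}a^{n-5}$. The circumcentre can be generated as $ag^\perp/|g^\perp|$, where $g$ is an independent Gaussian vector and $g^\perp$ is its component orthogonal to the $b_j$. For our four points, the density of $(\mathbf b,g)$ has the additional factor
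$$
\exp\big(K\ip{x_1+x_2}{y}+K\ip{x_1'+x_2'}{y'}\big).
$$
By \eqref{eq:smallball}, with probability $1-O(1/K)$ each point is at distance at least $K^{-2}$ from the linear span of the others. Also $|g^\perp|\geq|g|/2$ outside an exponentially unlikely event. When both statements hold, $D,a\geq K^{-C}$, and the logarithm of the density is $K^C$-Lipschitz in $\mathbf b$ on a ball of radius $K^{-C}$. The claim follows.

Let $z_1,z_2,z_3$ be independent centred Gaussian vectors with covariances $\rho_j^2I$ and densities $\gamma_j$. Here $\rho_1=n^{-C}$ is small enough for the claim, and $\rho_{j+1}=\rho_j/n^3$. In \eqref{eq:cycle}, translate $\mathbf b$ by $(z_1+z_2,z_1,z_2)$, which leaves the fourth factor unchanged. Put $\theta=\delta^8/3$, $w=W(b_1+\cdot)$ and $G=W(b_3+\cdot)$. With probability at least $\theta$ over $\mathbf b$,
$$
\E_{z_1}\big|\E_{z_2}w(z_1+z_2)G(z_2)\big|^2\geq\theta^2.
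$$
Let $\varphi=w\sqrt{\gamma_1}$. Translation by $z$ changes $\sqrt{\gamma_1}$ by at most $|z|/\rho_1$ in $L^2$. So Plancherel's theorem gives $\int|\widehat\varphi|^2|\widehat{G\gamma_2}|^2\geq\theta^2-O(1/n)$. By \eqref{eq:bessel}, some ball of radius $n/\rho_2$, with centre $\xi$, carries at least $\theta^4/16$ of the mass of $|\widehat\varphi|^2$. Since $\widehat{\gamma_3}(\cdot-\xi)\geq1/2$ on this ball, Plancherel's theorem now gives
$$
\E_{z_1}\big|\E_{z_3}w(z_1+z_3)e_{-\xi}(z_3)\big|\geq c\theta^4.
$$

The laws of $b_1+z_1$ and $b$ are close. Hence there are measurable functions $\xi(\cdot)$ and $\omega(\cdot)$, with $|\omega|=1$, such that $\E\, W(b+z_3)\omega(b)e_{-\xi(b)}(b+z_3)\geq c\theta^5$. The laws of $(b+z_3,b)$ and $(b,b-z_3)$ are also close. By the definition of $W$,
$$
\Big|\E\, h(x)h(x')\int\gamma_3(x-x'-u)\,\omega(u)\,e_{-\xi(u)}(x-x')\,du\Big|\geq c\theta^5.
$$
Replace $x$ and $x'$ by samples from $\sigma_{x,K'}$ and $\sigma_{x',K'}$. For large $K'$ the new law is close to the old one. At a further cost of $O(1/n)$, we may keep the old points in the argument of $\gamma_3$. Averaging over the new points bounds the left side by $\E M(x,x')+O(1/n)$.
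\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inverse}]
Let $h=f_i$, and let $U_0$ be the restriction of $U$ to $N=\ker\ell_i\cap\ker\ell_i'$. Let $u,v$ be the images under $U$ of the basis of $N^\perp$ dual to $\ell_i,\ell'_i$. Then $x_i=x_0+u+v$, with $x_0$ determined by $U_0$. Every other $x_j$ is determined by $(U_0,u)$ or by $(U_0,v)$.

Apply Cauchy--Schwarz conditionally on $(U_0,v)$. This produces copies $u_1,u_2$ of $u$ and copies $x,x'$ of $x_i$. We have
\begin{equation}\label{eq:pair}
\ip x{x'}=1-\beta^2+\beta^2\zeta,
\end{equation}
where $c\leq\beta\leq1$ and $\zeta$ is the inner product of two independent uniform unit vectors in $\R^{n-d}$. In particular, $(x,x')$ is separated. Put $b=x-x'=u_1-u_2$, $m=(x+x')/2$, and $H_b(m)=h(m+b/2)h(m-b/2)$. A second application, conditional on $(U_0,u_1,u_2)$, produces a copy $m'$ of $m$ with
$$
\E H_b(m)H_b(m')\geq\eta^4.
$$

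The vector $b$ determines $\zeta$. If $|\zeta|\leq1/2$, then $v$ is at distance at least $c$ from the span of $u_1,u_2$ and the range of $U_0$. Its component normal to that span is what is resampled. So, given such a $b$, the pair $(m,m')$ is separated on a sphere of radius at least $1/2$ in $b^\perp$. By Lemma~\ref{lem:pairs}(a),
\begin{equation}\label{eq:W}
\E\, h(x)h(x')W(b,m)\geq\eta^4/2,
\end{equation}
where $W(b,\cdot)=P_{2c/n}H_b$ if $|\zeta|\leq1/2$, and $W(b,\cdot)=0$ otherwise. Extend $W(b,\cdot)$ to a $C\sqrt n$-Lipschitz function from $\R^n$ to $[-1,1]$.

Sample $y\sim\sigma_{x,K}$ and $y'\sim\sigma_{x',K}$. We may replace $m$ by $(y+y')/2$ in \eqref{eq:W}, at a cost of $O(1/n)$. By \eqref{eq:pair}, the density of $(x,x')$ with respect to $\sigma\times\sigma$ is proportional to
$$
(1-\zeta^2)^{(n-d-3)/2}\big(1-\ip x{x'}^2\big)^{-(n-3)/2}.
$$
Its logarithmic derivative is $O(n)$ for $|\zeta|\leq2/3$. Hence the law of $(x,x',y,y')$ is close to one in which, given $(y,y')$, the points $x,x'$ are independent with laws $\sigma_{y,K}$ and $\sigma_{y',K}$. Lemma~\ref{lem:local} now gives $\E M(x,x')\geq2\theta$, where $\theta=\eta^C$.

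Put $R=(K')^6$. For each $x$, use \eqref{eq:bessel} to list at most $2/\theta^2$ frequencies for $\widehat h_x$. This can be done measurably, by choosing greedily from a countable dense set. With probability at least $\theta$, the lists of $x$ and $x'$ contain frequencies within $2R$ of each other. A random grid of cubes of side $4nR$ separates two such frequencies with probability at most $1/2$. Fix a suitable grid, and label $x$ by the cubes that meet its list. By Lemma~\ref{lem:pairs}(b), some cube labels a set $B$ with $\sigma(B)\geq\theta^C$.

Let $\xi$ be the centre of this cube. For $x\in B$, let $\xi(x)$ be a listed frequency in it. For suitable unimodular $\omega(x)$, the function
$$
\psi(z)=\int_B\omega(x)\,e_{\xi-\xi(x)}(z)\,\frac{d\sigma_{x,K'}}{d\sigma}(z)\,d\sigma(x)
$$
satisfies $|\psi|\leq1$, $|\nabla\psi|\leq n^C$ and $\int he_{-\xi}\psi\,d\sigma\geq\theta\sigma(B)$. Since $\|\psi-P_t\psi\|_2\leq\sqrt t\,\|\nabla\psi\|_2$, the proposition follows.
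\end{proof}

We can now settle the measurable case, in a density form.

\begin{theorem}\label{thm:sphere}
Let $0<\alpha\leq1/2$ and $n\geq\alpha^{-C}$. Let $A$ be a Borel subset of a sphere of radius $R\in[3,4]$ in $\R^n$, with normalized measure at least $\alpha$. Then $A$ contains an isometric copy of $X$.
\end{theorem}

\begin{proof}
Let $C_0$ serve in both Proposition~\ref{prop:heat} and Proposition~\ref{prop:inverse}. Set
$$
\eta=\frac{(\alpha/2)^{C_0}}{4k},\quad \gamma=\frac{\eta^{C_0}}2,\quad \varepsilon_1=n^{-C_0},\quad \varepsilon=\frac{\gamma^2\varepsilon_1}2,\quad L=\log\frac2\varepsilon,\quad\delta=\frac\eta{C_0L},
$$
and $\tau=\min(\delta^{C_0},c\gamma^3)$ with $c$ small. Since $L=O(\log n)$, a large enough $C$ ensures that $n\geq200L/(\alpha\tau)$, that $\delta\geq2/n$, and that $\eta\geq(n/2)^{-1/C_0}$.

Consider a subsphere of codimension $j\leq n/2$ and radius $R'>0$. Rescale it to a unit sphere, let $f$ be the indicator of $A$ on it, and give it the score
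$$
\frac{2L}\alpha\int f\,d\sigma+\int_{\varepsilon/2}^1\|P_tf\|_2^2\,\frac{dt}t-\frac{\tau j}4-\frac{3L}\alpha(R^2-R'^2).
$$
The second term lies in $[0,L]$, and the original sphere scores at least $2L$. Choose a subsphere whose score is at least $2L$ and within $\tau/4$ of the supremum. It has $\int f\geq\alpha/2$, $R'^2\geq8$ and $j\leq12L/(\alpha\tau)<n/2-1$. We work on it with $s=R'^{-2}$. It is enough to show that $\Lambda(f)>0$.

For a unit vector $u$, let $\Delta^u=\sum R_{ab}^2$, where the sum is over pairs from an orthonormal basis of $u^\perp$. Then $P_t^u=e^{t\Delta^u}$ is the heat semigroup of the rescaled slices orthogonal to $u$. Passing to the slice through a uniform random point preserves the mean of $f$ on average, and lowers $R'^2$ by at most $32/n$ on average. Our choice of subsphere therefore gives
\begin{equation}\label{eq:regular}
\int_{\varepsilon/2}^1\big(\|P^u_tf\|_2^2-\|P_tf\|_2^2\big)\frac{dt}t\leq\frac\tau2+\frac{96L}{\alpha n}\leq\tau.
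\end{equation}

The operators $-\Delta^u$ and $-\Delta$ commute, and their joint eigenvalues satisfy $0\leq\mu\leq\lambda$. Summing over the rotations that move $u$ gives
$$
\ip{g}{(\Delta^u-\Delta)g}=\int\big(\ip{\nabla g}u^2+\ip xu^2|\nabla g|^2\big)\,d\sigma.
$$
For $t'\leq t$ we have $e^{-2t'\mu}-e^{-2t'\lambda}\geq2t'(\lambda-\mu)e^{-2t\lambda}$. So the part of \eqref{eq:regular} over $[t/2,t]$ implies \eqref{eq:influence}. Proposition~\ref{prop:heat} gives $\Lambda(P_\varepsilon f)\geq(4k-1)\eta$.

Let $h=f-P_\varepsilon f$. Then $\|P^u_{\varepsilon_1}h\|_2^2$ is the integral of $e^{-2\varepsilon_1\mu}(1-e^{-\varepsilon\lambda})^2$ against the joint spectral measure of $f$. This multiplier is at most $\gamma^2$ unless $\varepsilon\lambda>\gamma$ and $\varepsilon\mu<\gamma/2$. In that case $e^{-2t\mu}-e^{-2t\lambda}\geq c\gamma$ for $t\in[\varepsilon/2,\varepsilon]$. By \eqref{eq:regular},
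$$
\|P^u_{\varepsilon_1}h\|_2^2\leq\gamma^2+C\tau/\gamma<\eta^{2C_0}.
$$
Given $\xi$, choose $u$ with $\xi\in\R u$. Since $e_\xi$ is constant on slices,
$$
\|P_{\varepsilon_1}(he_{-\xi})\|_2\leq\|P^u_{\varepsilon_1}(he_{-\xi})\|_2=\|P^u_{\varepsilon_1}h\|_2<\eta^{C_0}.
$$
By Proposition~\ref{prop:inverse}, replacing $P_\varepsilon f$ by $f$ in one argument of $\Lambda$ costs less than $\eta$. Hence $\Lambda(f)\geq(3k-1)\eta>0$.
\end{proof}

\section{Invariant means and the full theorem}\label{sec:means}

In this section $n$ is fixed, and constants may depend on it. Let $\F\subseteq\R$ be a countable real closed field containing the coordinates of the $a_j$ and the coefficients of the $\ell_i$ and $\ell_i'$. Put $V=\F^n$. Characters of $V$ and $\F$ are not assumed to be continuous. Fix a closed ball $B$ about the origin, of integer radius $\rho\geq4$. Let $Q=[-10\rho,10\rho)^n$, and identify $Q\cap V$ with the group $G=V/20\rho\mathbb Z^n$.

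A \emph{content} is a nonnegative, finitely additive, translation-invariant measure on all bounded subsets of $V$ that gives the unit cube mass $1$. It agrees with volume on Jordan measurable sets, and its image under an invertible $\F$-linear map is a multiple of a content. Up to normalization, contents are the same as invariant means on $G$.

Fix an extreme invariant mean on $G$, written $\int$. We view it as an ergodic measure on the Stone--\v Cech compactification of $G$, and use the associated spaces $L^p$. Write $T_xf=f(\cdot+x)$. By ergodicity, the eigenfunctions of $T$ are the multiples of the characters of $G$.

A \emph{phase} is a function $\chi(x)\lambda(|x|^2)$ on $Q\cap V$, where $\chi$ and $\lambda$ are characters of $V$ and $\F$.

\begin{lemma}\label{lem:orth}
If $w$ is continuous on $\overline Q$, then $\int w(x)\chi(x)\lambda(|x|^2)=0$ unless both $\chi$ and $\lambda$ are continuous.
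\end{lemma}

\begin{proof}
We may assume that $w$ vanishes near the boundary. If $\lambda$ is continuous, absorb it into $w$. A discontinuous $\chi$ has $|\chi(t)-1|\geq1$ for arbitrarily small $t$, and translating by such $t$ gives $\int w\chi=0$. If $\lambda$ is discontinuous, the first case shows that the small translates of the integrand are pairwise orthogonal. They all have the same integral, which must then vanish by Bessel's inequality.
\end{proof}

We also use a sequential version. A Gaussian law on a subspace of $V$, or the uniform law on $[0,1]$, is the weak limit of probability measures $\nu_N$ on its $\F$-points such that $\int w\chi\,d\nu_N\to0$ whenever $w$ is bounded and continuous and $\chi$ is discontinuous. To obtain them, extend F\o lner sets of the quotient by a lattice periodically, weight them by the density, and argue as in the first case above.

For a subspace $Y\subseteq V$, put $a_Y(\chi)=e^{-|\xi|^2}$ if $\chi=e_\xi$ on $Y$ with $\xi$ in the real span of $Y$. Put $a_Y(\chi)=0$ if $\chi$ is discontinuous on $Y$. Let $A_Y$ be the operator on $L^2$ with spectral multiplier $a_Y$. By the previous paragraph it is a strong limit of averages of translations, so it is a contraction on $L^\infty$. Also,
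\begin{equation}\label{eq:lip}
\|T_yA_Yf-A_Yf\|_2\leq2\pi|y|\,\|f\|_2\qquad(y\in Y).
\end{equation}

\begin{lemma}\label{lem:wild}
Let $\M$ be a space of matrices over $\F$ with a basis $M_1=I,M_2,\ldots,M_m$, where $M_2,\ldots,M_m$ are skew-symmetric. Suppose that $\M b_1+\M b_2+\M b_3$ has dimension $3m$ for some $b_1,b_2,b_3$. Let $h\in L^\infty$ be real, supported in $B$ and orthogonal to all phases, with $|h|\leq1$. Write $h_b=hT_bh$ and $A_b=A_{(\M b)^\perp}$. Then, for every $\delta>0$, the set
$$
\{b\in V:|b|\leq1,\ \ip{A_bh_b}{h_b}\geq\delta\}
$$
is null for every content.
\end{lemma}

\begin{proof}
Suppose that this set has positive content for some content $\nu$. Call any set with positive $\nu$-content \emph{large}.

We use the following observation twice. Suppose that $|w_b|\leq1$, and that $\ip{h_b}{w_b}$ is positive and bounded away from zero, for all $b$ in a large subset $E$ of the unit ball. Then there are fixed $t,b$ and a large set of $b'$ such that $b,b-t,b',b'-t\in E$ and both
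\begin{equation}\label{eq:four}
\Big|\int w_b\overline{w_{b'}}\;T_t\big(\overline{w_{b-t}}\,w_{b'-t}\big)\Big|
\end{equation}
and the Gram determinant $D(t,b,b')$ of the vectors $M_at,M_ab,M_ab'$ are bounded away from zero.

To see this, put $w_b=0$ outside $E$. Choose $t_0$ in the unit ball with $D(t_0,\cdot,\cdot)\not\equiv0$, and let $t_j=jt_0/N$ for $1\leq j\leq N$. Regard $T_{t_j}(hw_{b-t_j})$ as a function of both the point of $G$ and $b$. By invariance, these $N$ functions all have the same positive inner product with $T_bh$. For large $N$ they cannot be pairwise orthogonal. Hence, for some $t=t_j-t_i\neq0$, the functions $z_b=w_bT_t\overline{w_{b-t}}$ have a nonzero weak integral $z=\int z_b\,d\nu(b)$. Proper algebraic sets are null, so we can fix $b$ with $\ip{z_b}z\neq0$ and $D(t,b,\cdot)\not\equiv0$. Then $|\ip{z_b}{z_{b'}}|$ is bounded away from zero on a large set. Removing a small neighbourhood of the zeros of $D(t,b,\cdot)$ proves the observation.

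First take $w_b=A_bh_b$. Name the four factors in \eqref{eq:four} as $w^1=w_{b'},w^2,w^3,w^4$, and call the corresponding vectors $b^1,\ldots,b^4$. Any three of the spaces $\M b^j$ are independent, uniformly in $b'$. So there are uniformly bounded linear maps $L,L'$ such that, for all $y$,
$$
y-Ly,\ y-L'y\perp\M b^1,\qquad Ly\perp\M b^3+\M b^4,\qquad L'y\perp\M b^2+\M b^4.
$$
Translate the integrand by $Ly+L'y'$. By \eqref{eq:lip},
$$
\int w^1w^2w^3w^4=\int T_{y+y'}w^1\cdot T_{Ly}w^2\cdot(T_{L'y'}w^3)w^4+O(|y|+|y'|).
$$
Average $y$ and $y'$ over F\o lner sets of $G$, inserting the indicator of a small fixed ball for each. Apply Cauchy--Schwarz twice to remove the factors that depend on only one of $y,y'$. The mean ergodic theorem and Wiener's lemma then show that $\sum_\chi|\ip{w^1}\chi|^4$ is bounded away from zero, where $\chi$ runs over the characters of $G$. It follows that, for a large set of $b$, there is a character $\chi_b$ for which both $|\ip{h_b}{\chi_b}|$ and $a_{(\M b)^\perp}(\chi_b)$ are bounded away from zero. Thus
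$$
\chi_b(x)=\lambda_b\big(\ip{M_1b}x,\ldots,\ip{M_mb}x\big)\,e_{\xi_b}(x),
$$
where $\lambda_b$ is a character of $\F^m$ and $\xi_b$ is bounded.

Now apply the observation with $w_b$ a unimodular multiple of $\chi_b$. It gives $\chi_b\overline{\chi_{b-t}}=\chi_{b'}\overline{\chi_{b'-t}}$. On the orthogonal complement of $\M(b-t)+\M(b'-t)$, the vectors $(\ip{M_ab}x)_a$ and $(\ip{M_ab'}x)_a$ agree. They take any prescribed value $s$ at a point with $|x|=O(|s|)$. So $\lambda_{b'}\overline{\lambda_b}$ is continuous, with bounded frequency. Since $b$ is fixed, we conclude, on renaming $b'$ as $b$, that for a large set of $b$,
$$
\chi_b(x)=\lambda(\ip bx)\,\beta(b,x)\,e_{\xi'_b}(x).
$$
Here $\lambda$ is a fixed character of $\F$, $\beta$ is a fixed bicharacter with $\beta(x,x)=1$, and $\xi_b'$ is bounded.

Put $g(x)=h(x)\overline{\lambda(|x|^2/2)}$. Extend $\int$ periodically to $V$, and let $W_bf=\overline{\beta(b,\cdot)}\,f(\cdot+b)$ act on the resulting space $L^2(V)$. Restricting to a large set on which $\xi_b'$ is nearly constant, we find $\xi$ such that $|\ip{W_bg}{ge_\xi}|$ is bounded away from zero on a large set.

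We claim that $\beta$ is continuous. Let $\psi\geq0$ be a compactly supported Lipschitz function equal to $1$ on the unit ball. The weak integral
$$
H=\int\psi(b)\;W_bg\otimes\overline{W_bg}\;d\nu(b)
$$
is a nonzero positive Hilbert--Schmidt operator. Since $W_bW_{b'}=\beta(b,b')W_{b+b'}$, we have $\|W_bHW_b^*-H\|=O(|b|)$. So the top eigenspace of $H$, of finite dimension $N$, is nearly invariant under $W_b$ for small $b$. Compress the relation $W_bW_{b'}=\beta(b,b')^2W_{b'}W_b$ to this eigenspace and take determinants. We get $\beta(2Nb,b')=\beta(b,b')^{2N}\to1$ as $b,b'\to0$, which proves the claim.

We may therefore absorb $\beta(b,\cdot)$ into $e_{\xi'_b}$. Then, for some $\xi$, the quantity $|\ip{T_bg}{ge_\xi}|$ is bounded away from zero on a large set. By Wiener's lemma, $g$ is not orthogonal to all characters of $G$. So $h$ is not orthogonal to all phases, a contradiction.
\end{proof}

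\begin{theorem}\label{thm:transfer}
Let $n$ be a multiple of $4^k$ that is large in terms of $X$. Suppose that some $r$-colouring of $\R^n$ has no monochromatic copy of $X$. Then $B$ can be covered, up to a null set, by $r$ Borel sets none of which contains a copy of $X$.
\end{theorem}

\begin{proof}
We construct an average over exact copies of $X$ in $V$, show that it depends only on phases, and then evaluate it.

\emph{The average.} Take anticommuting symmetric integer matrices $J_1,\ldots,J_{2k}$ with $J_a^2=I$, block diagonal with blocks of size $4^k$. Tensor products of the two real Pauli matrices provide these. For $v\neq0$, the vectors $J_av$ are orthogonal and have length $|v|$. Let $\ell'_{k+1},\ldots,\ell'_{k+d}$ be the coordinate functions on $\R^d$, and let $\varepsilon>0$ be a small rational. Choose the following data over $\F$, in order:
\begin{itemize}
\item an orthogonal matrix $O$ from a finite set;
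\item a vector $v$ with $0<|v|\leq\varepsilon$, according to a content normalized to have mass $1$ there;
\item an orthonormal frame $(\omega_1,\ldots,\omega_{2k+3d})$ orthogonal to all the $J_av$, from a fixed finite set of frames in $\F^{n-2k}$, transported by an isometry depending on $v$;
\item independent points $z_1,\ldots,z_k,z'_1,\ldots,z'_{k+d}$ from a finite subset of the unit circle;
\item a number $t\in[0,1]$, according to $\nu_N$.
\end{itemize}
Put $y_i=z_{i1}J_{2i-1}v+z_{i2}J_{2i}v$ and $y'_i=\varepsilon t(z'_{i1}\omega_{2i-1}+z'_{i2}\omega_{2i})$. Let $\Omega$ be the matrix formed by the last $d$ frame vectors, and define
$$
U_1a=\sum_{i\leq k}\ip{\nabla\ell_i}a\,y_i+\sum_{i\leq k+d}\ip{\nabla\ell'_i}a\,y'_i,\qquad U=O\big(U_1+\Omega(I-U_1^TU_1)^{1/2}\big).
$$
Then $U:\F^d\to V$ is a linear isometry, and $U_1^TU_1$ does not depend on the circle points.

Average over the data, with the limit in $N$ innermost. Finally, let the three finite sets become equidistributed. Take both limits along ultrafilters, and call the resulting mean $\E$. Because of $O$, a continuous function of $U$ has its Haar mean. Set
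$$
\mathcal L(f_1,\ldots,f_k)=\E\int\prod_jT_{Ua_j}f_j.
$$

\emph{Only phases matter.} Suppose that $|f_j|\leq1$ for all $j$, and that $f_i=h$ is as in Lemma~\ref{lem:wild}. We show that $\mathcal L=0$. Up to a common translation, $Ua_j$ depends on $z_i,z_i'$ only through $\ell_i(a_j)Oy_i+\ell_i'(a_j)Oy_i'$. For $j\neq i$, at most one of these two terms is present. Two applications of Cauchy--Schwarz give
$$
|\mathcal L|^4\leq\E\,\ip{T_{tw}h_b}{h_b},\qquad b=O(y_i-\tilde y_i),\quad tw=O(y_i'-\tilde y_i'),
$$
where a tilde means that the circle point is resampled.

Fix $O$ and the two circle points defining $b$, which we may take to be distinct. Then $b=OJv$ for a nonzero combination $J$ of $J_{2i-1}$ and $J_{2i}$. So $b$ is distributed according to a multiple of a content, restricted to a ball. The space $\M=O\operatorname{span}(J_a)J^{-1}O^{-1}$ satisfies the hypotheses of Lemma~\ref{lem:wild}; for the dimension condition, use vectors from three different blocks. Hence $\ip{A_bh_b}{h_b}$ has mean zero over $v$.

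Given $b$, the law of $w$ tends to a fixed rotation-invariant law on $Y=(\M b)^\perp$ with no atom at zero. Let $\delta>0$. Once the finite sets are well enough distributed, the average over $w$ and $t$ satisfies
$$
|\E_{w,t}\,\chi(tw)|\leq\delta+C_\delta\,a_Y(\chi)
$$
for every character $\chi$. Indeed, if $\chi$ is discontinuous on $Y$, then the directions along which it is continuous form a proper subspace of $Y$. If $\chi=e_\xi$ on $Y$ with $\xi$ large, then $|\ip\xi w|$ is large with high probability. In the remaining case $a_Y(\chi)$ is bounded below. The spectral theorem now gives $|\mathcal L|^4\leq\delta$, as required.

\emph{Evaluation.} The characters of $V$ form an $\F$-vector space, written additively, with $(a\chi)(x)=\chi(ax)$. So do the characters of $\F$. In each, choose a linear complement to the continuous characters, and let $\Gamma$ be the product of the two complements. Let $Z$ be the compact dual of the discrete group $\Gamma$, with the dual action of $\F$. Define $\theta:Q\cap V\to Z$ by $\theta(x)(\chi,\lambda)=\chi(x)\lambda(|x|^2)$. By Lemma~\ref{lem:orth}, the map $x\mapsto(x,\theta(x))$ identifies the closed span of the phases with $L^2(Q\times Z)$.

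We claim that, for bounded $\varphi_j$ supported in $B\times Z$,
\begin{equation}\label{eq:formula}
\mathcal L(\varphi_1,\ldots,\varphi_k)=\int\prod_j\varphi_j\Big(x+Ua_j,\ \kappa_0+\sum_{l=1}^da_{jl}\kappa_l\Big)\,dx\,d\kappa_0\cdots d\kappa_d\,dU,
\end{equation}
with normalized Lebesgue and Haar measures on the right. By H\"older's inequality and density, we may take $\varphi_j=w_j(x)\chi_j(x)\lambda_j(|x|^2)$, where $w_j$ is continuous and supported in $2B$, and $(\chi_j,\lambda_j)\in\Gamma$. Put $(\chi^0,\lambda^0)=\sum_j(\chi_j,\lambda_j)$ and $(\chi^l,\lambda^l)=\sum_ja_{jl}(\chi_j,\lambda_j)$. Let $u_l$ be the columns of $U$. Since $|a_j|=1$, the product of the phases at the points $x+Ua_j$ is
$$
\chi^0(x)\,\lambda^0(|x|^2+1)\prod_{l=1}^d\chi^l(u_l)\,\lambda^l(2\ip x{u_l}).
$$
If all these characters are trivial, the two sides of \eqref{eq:formula} agree. Otherwise the right side is zero, and we check that the left side is too.

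If $\lambda^0\neq0$, the integral over $x$ vanishes by Lemma~\ref{lem:orth}. If $\chi^0\neq0$, it vanishes unless $\chi^0$ is continuous on the orthogonal complement of the range of $U$. That forces the range to contain a fixed nonzero vector, which is a closed event of Haar measure zero. If $\chi^0=\lambda^0=0$, it vanishes unless every $\lambda^l$ is zero. In this last case it equals $\prod_l\chi^l(u_l)$ times a continuous function of $U$, and some $\chi^l$ is nonzero. Apply Cauchy--Schwarz, resampling $z'_{k+l}$. We obtain the mean of $\chi^l(tw)$ times a continuous function of $t$, where $tw=O(y'_{k+l}-\tilde y'_{k+l})$. The average over $t$ is zero unless $w$ lies in a fixed proper subspace, and this has limiting probability zero. So \eqref{eq:formula} holds.

\emph{The Borel sets.} Let $f$ be the indicator of the part of one colour class in $B$. Let $\varphi\geq0$ be its conditional expectation on $Q\times Z$. Clearly $\mathcal L(f,\ldots,f)=0$. Since $f-\varphi$ is orthogonal to all phases, $\mathcal L(\varphi,\ldots,\varphi)=0$ as well.

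In \eqref{eq:formula}, the integral over $(x,\kappa_0)$ is a nonnegative continuous function of $(U,\kappa_1,\ldots,\kappa_d)$. It therefore vanishes everywhere, and in particular when $\kappa_1=\cdots=\kappa_d=0$. Using a countable dense set of $U$ and continuity of translation, we find that, for almost every $\kappa$,
$$
\int\prod_j\varphi(x+Ua_j,\kappa)\,dx=0\qquad\text{for every linear isometry }U:\R^d\to\R^n.
$$
For such $\kappa$, the Lebesgue density points of $\{x:\varphi(x,\kappa)>0\}$ form a Borel set containing no copy of $X$. The $r$ functions $\varphi$ sum to the indicator of $B$. So, for almost every $\kappa$, these $r$ sets cover $B$ up to a null set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $|X|\geq2$ and rescale $X$ to have circumradius $1$. Suppose that some $r$-colouring of $\R^n$ avoids $X$. Restrict it to a subspace whose dimension is a multiple of $4^k$ and at least $n/2$. By Theorem~\ref{thm:transfer}, some Borel set with no copy of $X$ occupies at least a $1/r$ fraction of the shell $\{3\leq|x|\leq4\}$. It then has measure at least $1/r$ on one of the spheres in this shell. For $n\geq r^C$, this contradicts Theorem~\ref{thm:sphere}. The last assertion follows from Lemma~\ref{lem:gale}.
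\end{proof}

\begin{remark}
We have not decided whether dimension $O(\log r)$ suffices for these sets, and the method does not reach every Ramsey set. For six points on a circle, the values of any quadratic polynomial satisfy a fixed linear relation. Quadratic phases then give counterexamples to Proposition~\ref{prop:inverse}, and they cannot be removed by passing to a subsphere of small codimension.
\end{remark}

\end{document}
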